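\documentclass[11pt,oneside,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\bG{\mathbf{G}}
\newcommand\tG{\widetilde{\mathbf{G}}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cH{\mathcal{H}}
\newcommand\cG{\mathcal{G}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fr{\mathfrak{r}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fL{\mathfrak{L}}
\newcommand\fM{\mathfrak{M}}
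\newcommand\fO{\mathfrak{O}}
\newcommand\bs{\backslash}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}

\title[Finite subgroups of an arithmetic lattice]{On the number of finite subgroups\\ of an arithmetic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible congruence lattice of covolume $V$ in a semisimple Lie group has $O(V^{1-\delta})$ conjugacy classes of finite subgroups and of torsion elements, with constants depending only on the Lie group. The same bound holds for every irreducible higher rank lattice that is non-uniform, or is not of type $A_n$, $D_4$ or $E_6$. We obtain a linear bound for all arithmetic lattices, and a sublinear bound for all irreducible higher rank lattices, which confirms a conjecture of Samet. The geometric result behind these bounds is a power saving for the volume of the thin part of a congruence orbifold, conjectured by Fr\k{a}czyk, Hurtado and Raimbault.
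\end{abstract}

\maketitle

\section{Introduction}

An arithmetic group has finitely many finite subgroups up to conjugacy. This goes back to Jordan, and to Borel and Harish-Chandra, and it was given a quantitative form by Samet \cite{Sa}. Let $G$ be a connected semisimple Lie group with finite center and no compact factors. For a lattice $\Gamma<G$, write $V(\Gamma)$ for its covolume and $f(\Gamma)$ for the number of conjugacy classes of its \emph{maximal} finite subgroups. Samet proved that $f(\Gamma)\le c(G)V(\Gamma)$, and that $f(\Gamma)=o(V(\Gamma))$ for irreducible lattices when $G$ has higher rank and property (T). He conjectured that in a higher rank simple group the number of classes of torsion elements is sublinear too.

We drop the maximality, and we save a power of the covolume. Let $F(\Gamma)$ be the number of conjugacy classes of \emph{all} finite subgroups of $\Gamma$, and $t(\Gamma)$ the number of conjugacy classes of elements of finite order. If $\Gamma$ is irreducible and arithmetic, let $\overline\Gamma$ be the smallest congruence lattice containing $\Gamma$ and the center of $G$ (see \ref{ss:cong}).

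\begin{thm}\label{thm:main}
There are constants $c,\delta>0$, depending only on $G$, such that $F(\Gamma)+t(\Gamma)\le c\,V(\Gamma)$ for every arithmetic lattice $\Gamma<G$, and
\begin{equation*}
 F(\Gamma)+t(\Gamma)\le c\,\frac{V(\Gamma)}{V(\overline\Gamma)^{\delta}}
\end{equation*}
if $\Gamma$ is irreducible. In particular, $F(\Gamma)+t(\Gamma)\le c\,V(\Gamma)^{1-\delta}$ for every irreducible congruence lattice.
\end{thm}

The constants do not depend on the commensurability class, or on the degree of its field of definition. By the arithmeticity theorems, the linear bound covers all lattices when $G$ has no factor locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$. Fuchsian triangle groups show that arithmeticity cannot simply be omitted.

\medskip
In higher rank we can say more.

\begin{thm}\label{thm:high}
Assume that $G$ has real rank at least $2$.
\begin{enumerate}
\item There are $c,\delta>0$, depending only on $G$, such that
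\begin{equation*}
F(\Gamma)+t(\Gamma)\le c\,V(\Gamma)^{1-\delta}
\end{equation*}
for every non-uniform irreducible lattice $\Gamma<G$. If no simple factor of $G$ has type $A_n$, $D_4$ or $E_6$, this holds for every irreducible lattice.
\item For every sequence $\Gamma_n$ of pairwise non-conjugate irreducible lattices in $G$, we have $F(\Gamma_n)+t(\Gamma_n)=o(V(\Gamma_n))$.
\end{enumerate}
\end{thm}

Part (2) contains Samet's conjecture. It also covers products of rank one groups, which were left open in \cite{Sa}; for these it relies on the Stuck--Zimmer theorem for lattices, recently proved by Machado and Yifrach \cite{MY}. In rank one, Samet found that $f$ can grow linearly in $\SO(n,1)$. In Section \ref{sec:ex} we show the same for $\SU(n,1)$. We also show that $f$ can grow like a power of the covolume along congruence lattices, and that $\delta$ has to depend on $G$.

\medskip
The finite subgroups of $\Gamma$ are accounted for by the thin part of $M=\Gamma\bs X$, where $X$ is the symmetric space of $G$. Let $M_{\le r}$ be the image in $M$ of the set of points that some non-central element of $\Gamma$ moves by at most $r$. Most of the paper is devoted to the following statement.

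\begin{thm}\label{thm:thin}
There are $c,\delta>0$, depending only on $G$, such that for every irreducible arithmetic lattice $\Gamma<G$ and every $r>0$,
\begin{equation*}
 \frac{\vol(M_{\le r})}{\vol(M)}\le c\,e^{r}\,V(\overline\Gamma)^{-\delta}.
\end{equation*}
\end{thm}

Take $r$ to be a small multiple of $\log\vol(M)$. Since there are finitely many arithmetic lattices of bounded covolume up to conjugacy \cite{BP}, we find $\alpha,\beta>0$ with
\begin{equation*}
\vol\big(M_{\le\beta\log\vol(M)}\big)\le\vol(M)^{1-\alpha}
\end{equation*}
for all irreducible congruence lattices in $G$. This is Conjecture 1.1 of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR2}. A power saving was known for the congruence subgroups of one fixed lattice (\cite[Theorem 1.12]{7s}, see also \cite{FL}), and, for a smaller radius, for torsion-free congruence lattices in $\mathrm{PGL}_2(\R)$ and $\mathrm{PGL}_2(\CC)$ \cite{Fr}. In general, the best results were a saving exponential in the degree of the trace field \cite{FHR1}, and convergence to zero without a rate \cite{FHR2}. An effective rate for higher rank simple groups, by ergodic methods, is announced in \cite{GMSY}.

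The proof of Theorem \ref{thm:thin} has three parts. First, if the thin part has relative volume $\theta$, then at a comparable proportion of the points the elements of displacement $r+O(\log(2/\theta))$ generate a Zariski dense group. This is a quantitative form of the Borel density theorem for invariant random subgroups \cite{7s}, whose qualitative form is used in \cite{FHR2}; compare also \cite{GLM}. Second, we count Zariski dense \emph{tuples} of short elements, rather than single elements. A tuple has no centralizer and is essentially determined by its traces, so no orbital integrals or volumes of tori are needed. Third, we show that such a tuple has few fixed points in any large congruence action.

\medskip
Two cases remain open. For uniform higher rank lattices of types $A_n$, $D_4$ and $E_6$, we save a power of $V(\overline\Gamma)$, but do not prove that a power of $V(\Gamma)$ can be saved. This would follow from the expected bound on the congruence kernel. Conversely, it would imply a polynomial bound on abelianizations, which we do not know how to obtain without the congruence subgroup property (see \ref{ss:ab}). Also, we do not treat non-arithmetic lattices.

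\section{Generalities}\label{sec:gen}

In this section and the next, $G$ has trivial center and $\Gamma<G$ is an irreducible arithmetic lattice. The letter $C$ denotes a positive constant that depends only on $G$ and may change from one occurrence to the next.

\subsection{}
Write $X=G/K$, with base point $o$ and curvature in $[-1,0]$, and put $|g|=\dist(o,go)$. Thus $|g^{-1}\gamma g|$ is the displacement of $\gamma$ at $go$. The functions $|g|$ and $\log\|\Ad g\|$ are comparable, and the ball $\{|g|\le R\}$ has Haar measure at most $Ce^{CR}$. We normalize the measure so that $V(\Gamma)=\vol(\Gamma\bs X)$. Let $\mu$ be the invariant probability measure on $\Gamma\bs G$. The relative volume of the thin part is
\begin{equation*}
\theta_r(\Gamma)=\mu\{\Gamma g \;:\; |g^{-1}\gamma g|\le r\text{ for some }1\ne\gamma\in\Gamma\}.
\end{equation*}
It does not decrease when $\Gamma$ is enlarged.

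\subsection{}
There are a number field $k$ and an absolutely simple adjoint $k$-group $\bG$ such that $G=\prod_{v\in S}\bG(k_v)^\circ$, where $S$ is the set of archimedean places at which $\bG$ is non-compact, and $\Gamma$ is an arithmetic subgroup of $\bG(k)$. Every lattice commensurable with $\Gamma$ also lies in $\bG(k)$ \cite[Proposition 1.2]{BP}. Let $\cO$ be the ring of integers of $k$, and put
\begin{equation*}
d=[k:\Q],\qquad \fg=\operatorname{Lie}\bG,\qquad N=\dim_k\fg .
\end{equation*}
The numbers $N$ and $|S|$ depend only on $G$, but $d$ does not. We regard $\bG$ as a subgroup of $\GL(\fg)$. An arithmetic subgroup preserves an $\cO$-lattice in $\fg$, so its traces lie in $\cO$. Zariski density always refers to $\bG$, and not to its restriction of scalars.

We will use the arithmetic Margulis lemma of \cite{FHR1} in the following form.

\begin{lemma}\label{lem:gap}
If the elements $\gamma\in\Gamma$ with $|g^{-1}\gamma g|\le R$ generate a Zariski dense subgroup for some $g\in G$, then $d\le CR$.
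\end{lemma}

Indeed, by Breuillard's theorem \cite{Br}, a finite subset of $\GL_N(\overline\Q)$ that generates a group which is not virtually solvable has normalized height at least $\varepsilon(N)>0$. Our set has normalized height at most $CR/d$, because $\Gamma$ is bounded at all places outside $S$.

\subsection{}\label{ss:cong}
Let $\pi:\tG\to\bG$ be the simply connected cover, and $z$ the order of its kernel. By strong approximation, $\tG(k)$ is dense in $\tG(\mathbb A_f)$. We call $\Gamma$ a \emph{congruence lattice} if it contains $\pi(\tG(k)\cap U)$ for some compact open subgroup $U<\tG(\mathbb A_f)$. Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\tG(k)$, and $U_\Gamma$ its closure in $\tG(\mathbb A_f)$. The smallest congruence lattice containing $\Gamma$ is
\begin{equation*}
\overline\Gamma=\Gamma\cdot\pi(\tG(k)\cap U_\Gamma).
\end{equation*}
We have $[\overline\Gamma:\Gamma]\le[\tG(k)\cap U_\Gamma:\widetilde\Gamma]$, which is at most the order of the congruence kernel of $\tG$. In a Lie group with non-trivial center, these notions are defined by passing to the adjoint group.

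Fix a maximal lattice $\Lambda$ containing $\Gamma$. By \cite[Propositions 1.4 and 2.9]{BP}, its preimage in $\tG(k)$ is $\widetilde\Delta=\tG(k)\cap\cP$, where $\cP=\prod_{v\nmid\infty}P_v$ is a compact open product of parahoric subgroups. The group $\Delta=\pi(\widetilde\Delta)$ is normal in $\Lambda$, and the exponent of $\Lambda/\Delta$ divides $z$. By \cite[Corollary 6.1]{Be} (see also \cite[Proposition 4.2]{BL}),
\begin{equation}\label{eq:index}
[\Lambda:\Delta]\le (2+V(\Lambda))^{C}.
\end{equation}

\subsection{}\label{ss:BT}
For a finite place $v$, let $\fp_v\subset\cO_v$ be the maximal ideal and $q_v$ its norm. By Bruhat--Tits theory \cite[\S\S3.4--3.5]{Ti}, $P_v=\cG_v(\cO_v)$ for a smooth affine model $\cG_v$ of $\tG$ with connected fibers. Its Lie algebra $\fL_v$ is a $P_v$-invariant lattice in $\fg\otimes k_v$. Let $P_v(i)$ be the kernel of reduction modulo $\fp_v^i$, with $P_v(0)=P_v$. Smoothness gives compatible $P_v$-equivariant isomorphisms
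\begin{equation}\label{eq:layer}
P_v(i)/P_v(j)\simeq\fp_v^i\fL_v/\fp_v^j\fL_v\qquad(i\le j\le 2i).
\end{equation}
Under these, the commutator map from $(P_v(i)/P_v(2i))^2$ to $P_v(2i)/P_v(3i)$ is the Lie bracket. For a non-zero ideal $\fa$ of $\cO$, put $\cP(\fa)=\prod_vP_v(v(\fa))$. A connected $N$-dimensional linear group over $\F_q$ has at most $(q+1)^N$ points, so $[\cP:\cP(\fa)]\le\Nm(\fa)^{2N}$.

After an unramified extension, $\tG$ becomes quasi-split, and one of its maximal split tori extends to a closed split torus of $\cG_v$. In particular, the special fiber of $\cG_v$ is not unipotent. The sum of the positive coroots is a cocharacter of this torus, and its derivative has $2$ as an eigenvalue in the adjoint representation. Hence
\begin{equation}\label{eq:bracket}
[\fL_v,\fL_v]\not\subset 2\fp_v\fL_v .
\end{equation}

\subsection{}\label{ss:gluck}
We need a weak form of Gluck's character estimate \cite{Gl}. There is $q_0=q_0(N)$ with the following property. Let $Q$ be the group of $\F_q$-points of a simply connected absolutely almost simple group of dimension $N$, where $q\ge q_0$. Then $|\chi(x)|\le q^{-1/4}\chi(1)$ for every non-trivial irreducible character $\chi$ of $Q$ and every non-central $x\in Q$.

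\section{Short generating sets}\label{sec:short}

\subsection{From the thin part to Zariski density}

\begin{prop}\label{prop:dense}
Suppose that $\theta=\theta_r(\Gamma)>0$. There is $R\le r+C\log(2/\theta)$ such that the group
\begin{equation*}
\langle\gamma\in\Gamma \;:\; |g^{-1}\gamma g|\le R\rangle
\end{equation*}
is Zariski dense for all $\Gamma g$ in a set of $\mu$-measure at least $\theta/C$.
\end{prop}

We begin by reducing Zariski density to linear algebra. The projection of $G$ to its first simple factor gives a homomorphism $G\to\bG(\CC)$ with Zariski dense image, which is injective on $\Gamma$. Up to isomorphism, it depends only on $G$. Let $(\rho_1,E_1)$ be the adjoint representation of $\bG(\CC)$. By Jordan's theorem, the irreducible representations of the finite subgroups of $\bG(\CC)$ have bounded dimension. Fix a non-trivial irreducible algebraic representation $(\rho_2,E_2)$ whose dimension exceeds this bound.

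A subgroup that is irreducible on both $E_1$ and $E_2$ is Zariski dense. For it is infinite, so the Lie algebra of its Zariski closure is a non-zero invariant subspace of $E_1$. Note also that only the identity acts on $E_i$ as a scalar.

Put $m=(\dim E_1)^2+(\dim E_2)^2$. Let $\cZ_j$ be the space of pairs $A=(A_1,A_2)$ of unital subalgebras $A_i\subset\End E_i$, neither consisting of scalars only, whose total dimension $\dim A$ is $j$. It is closed in a finite union of products of Grassmannians, hence compact, and $G$ acts on it by conjugation.

\begin{lemma}\label{lem:move}
There are a finite set $1\in B\subset G$ and $0<\kappa\le1$ such that, for every $j<m$ and every finite measure $\nu$ on $\cZ_j$, some $h\in B$ satisfies $\|h^{-1}\nu-\nu\|\ge\kappa\|\nu\|$ in total variation.
\end{lemma}

\begin{proof}
Otherwise, exhausting a countable dense subgroup of $G$ by finite sets and taking a weak limit, we obtain a $G$-invariant probability measure on some $\cZ_j$ with $j<m$. Such a measure is supported on fixed points. (This is Furstenberg's lemma: $G$ is generated by finitely many unipotent one-parameter subgroups, and a recurrent point of a unipotent flow on a projective space is fixed.) Thus, for $E=E_1$ or $E_2$, there is a $\bG(\CC)$-invariant algebra $\CC\subsetneq A\subsetneq\End E$.

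The radical of $A$ maps $E$ onto a proper invariant subspace, so it is zero. The connected group $\bG(\CC)$ fixes the central idempotents of $A$, so $A$ is simple. Therefore $E=E'\otimes E''$ and $A=\End E'\otimes1$, with both factors of dimension at least $2$. The simple Lie algebra $\fg_\CC$ normalizes $A$, so it acts through $\mathfrak{sl}(E')\oplus\mathfrak{sl}(E'')$. It acts faithfully on each factor, since $E$ is irreducible. If $(x_i)$ and $(x^i)$ are dual bases for the Killing form, then $\sum x_i\otimes x^i$ is a non-zero traceless operator on $E$ that commutes with $\fg_\CC$. This contradicts Schur's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Put $R_n=r+2n\max_{h\in B}|h|$. For $x=\Gamma g$, let $\Sigma_n(x)$ be the group generated by the elements $y\in g^{-1}\Gamma g$ with $|y|\le R_n$. Let $A_n(x)$ be the pair of algebras that it spans in $\End E_1$ and $\End E_2$. Then
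\begin{equation}\label{eq:incl}
h^{-1}A_n(x)h\subset A_{n+1}(xh)\qquad(h\in B).
\end{equation}
Define
\begin{equation*}
Y_{n,j}=\{x \;:\; \Sigma_n(x)\ne1,\ \dim A_n(x)\ge j\},\qquad p_{n,j}=\mu(Y_{n,j}).
\end{equation*}
We have $p_{0,4}=\theta$, and we need a lower bound for $p_{n,m}$.

Fix $n$ and $j<m$. Let $\nu$ be the image under $A_n$ of the restriction of $\mu$ to $Y_{n,j}\setminus Y_{n,j+1}$, and define $\nu'$ in the same way with $n+1$ in place of $n$. These are measures on $\cZ_j$. If $x\in Y_{n,j}\setminus Y_{n,j+1}$, then \eqref{eq:incl} is an equality unless $xh\in Y_{n+1,j+1}$. As $\mu$ is invariant, the positive part of $h^{-1}\nu-\nu'$ has mass at most $p_{n+1,j+1}$. Therefore
\begin{equation*}
\|h^{-1}\nu-\nu'\|\le\|\nu'\|-\|\nu\|+2p_{n+1,j+1}\qquad(h\in B).
\end{equation*}
Apply this to $1$ and to the element provided by Lemma \ref{lem:move}, and add. We get $(2+\kappa)\|\nu\|\le2\|\nu'\|+4p_{n+1,j+1}$. Since $\|\nu\|\ge p_{n,j}-p_{n+1,j+1}$ and $\|\nu'\|\le p_{n+1,j}$, it follows that
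\begin{equation*}
(2+\kappa)p_{n,j}\le2p_{n+1,j}+7p_{n+1,j+1}.
\end{equation*}
Consequently,
\begin{equation*}
p_{n+1,j}\ge\Big(1+\frac\kappa4\Big)p_{n,j}\qquad\text{or}\qquad p_{n+1,j+1}\ge\frac{\kappa}{14}\,p_{n,j}.
\end{equation*}
Start from $(n,j)=(0,4)$, and move to $(n+1,j)$ in the first case and to $(n+1,j+1)$ otherwise, until $j=m$. There are fewer than $m$ moves of the second kind. Since $p_{n,j}\le1$, there are at most $C\log(2/\theta)$ moves of the first kind. We end with $n\le C\log(2/\theta)$ and $p_{n,m}\ge(\kappa/14)^m\theta$.
\end{proof}

\begin{define}
A \emph{frame} is a tuple $(\gamma_1,\dots,\gamma_m)$ of elements of $\Delta$ that generates a Zariski dense subgroup, such that $\gamma_1=1$ and $\gamma_1,\dots,\gamma_{N^2}$ is a basis of $\End\fg$. It is \emph{$R$-short at $g\in G$} if $|g^{-1}\gamma_ig|\le R$ for all $i$. Its \emph{discriminant} is the non-zero algebraic integer
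\begin{equation*}
D=\det\big(\tr(\gamma_i\gamma_j)\big)_{i,j\le N^2}.
\end{equation*}
\end{define}

Conjugation by $\Lambda$ takes frames to frames.

\begin{corl}\label{cor:frames}
Suppose that $\theta=\theta_r(\Gamma)>0$. There is $R$ with $d\le R\le C(r+\log(2/\theta))$ such that $\Gamma$ contains a frame that is $R$-short at $g$, for all $\Gamma g$ in a set of $\mu$-measure at least $e^{-R}$.
\end{corl}

\begin{proof}
Let $\Sigma$ be one of the Zariski dense groups of Proposition \ref{prop:dense}, with its given generators. The map $x\mapsto x^z$ is dominant on $\bG$, so the operators $\rho_i(\gamma^z)$, $\gamma\in\Sigma$, span $\End E_i$. Now $\rho_i(\gamma^z)$ is a linear function of $\rho_i(\gamma)^{\otimes z}$. The span of the latter, over the words $\gamma$ of length at most $\ell$, grows strictly with $\ell$ until it stabilizes, so it stabilizes for some $\ell\le C$. Hence the $z$-th powers of words of length at most $C$ span both $\End E_1$ and $\End E_2$. They lie in $\Gamma\cap\Delta$, and we extract a frame from them. The inequality $d\le R$ holds, for a suitable $C$, by Lemma \ref{lem:gap}.
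\end{proof}

\subsection{Counting frames}
For the rest of the section, $R$ is a real number with $R\ge d$. Factors of the form $C^d$ are then absorbed by $e^{CR}$.

Consider the integers $\alpha\in\cO$ whose absolute value is at most $e^{CR}$ at the places of $S$, and at most $C$ at the other archimedean places. Two of them differ by at least $1$ at some place, so there are at most $e^{CR}$ of them, for a larger $C$. The non-zero ones satisfy
\begin{equation}\label{eq:small}
|\Nm\alpha|\le e^{CR},\qquad |\alpha|_v\ge e^{-CR}\quad(v\in S),
\end{equation}
the second inequality because $|\Nm\alpha|\ge1$. The group $\bG$ is compact at the archimedean places outside $S$. So these remarks apply to the trace of a product of at most three elements of $\Lambda$ that move a common point by at most $R$. They also apply to the discriminant of an $R$-short frame.

\begin{prop}\label{prop:count}
\leavevmode
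\begin{enumerate}
\item At any $g\in G$, at most $e^{CR}$ frames are $R$-short.
\item The set of $\Lambda g\in\Lambda\bs G$ such that some frame is $R$-short at $g$ has volume at most $e^{CR}$.
\end{enumerate}
\end{prop}

We stress that the volume in (2) is not normalized.

\begin{proof}
If one frame $(\gamma_i)$ is $R$-short at $g$, then each $\lambda\in\Lambda$ with $|g^{-1}\lambda g|\le R$ is determined by the traces $\tr(\lambda\gamma_i)$. This proves (1).

For (2), we first show that the frames that are $R$-short at some point fall into at most $e^{CR}$ conjugacy classes under $\Lambda$. There are at most $e^{CR}$ possibilities for the array of traces $\tr(\gamma_i\gamma_j\gamma_l)$, $i,j,l\le m$. Fix such a frame $(\gamma_i)$, with discriminant $D$, and let $(\gamma_i')$ be any frame with the same array. The array determines the coordinates of all $\gamma_i$ and $\gamma_i\gamma_j$ in the basis $\gamma_1,\dots,\gamma_{N^2}$. Hence there is a $k$-algebra automorphism $u$ of $\End\fg$ with $u(\gamma_i)=\gamma_i'$ for all $i$. By Zariski density, $u$ belongs to the group $\mathcal A$ of algebra automorphisms that preserve $\bG$. This group embeds in $\Aut(\bG)(k)$, so it contains $\bG(k)\cap G$ with index at most $C$.

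Let $\fO$ be the $\cO$-span of $\Lambda$, an order in $\End\fg$. Its stabilizer in $\bG(k)\cap G$ is discrete in $G$ and contains $\Lambda$, so it equals $\Lambda$ by maximality. Thus $\Lambda$ has index at most $C$ in the stabilizer of $\fO$ in $\mathcal A$. It follows that the frames $(u(\gamma_i))$ with a given value of $u^{-1}(\fO)$ form at most $C$ classes under $\Lambda$.

Put $L=\bigoplus_{i\le N^2}\cO\gamma_i$. The ring $u^{-1}(\fO)$ contains $L$ and has integral traces, so Cramer's rule gives
\begin{equation*}
L\subset u^{-1}(\fO)\subset D^{-1}L .
\end{equation*}
Every submodule of $D^{-1}L/L\simeq(\cO/D)^{N^2}$ is generated by $N^2$ elements. Hence $u^{-1}(\fO)$ takes at most $|\Nm D|^{N^4}\le e^{CR}$ values. This bounds the number of classes.

It remains to bound the measure of the set of points at which a given frame is $R$-short. Let $g$ and $gh$ be two such points, and let $v\in S$. The elements $g_v^{-1}\gamma_ig_v$, $i\le N^2$, form a basis of $\End(\fg\otimes k_v)$. Their norms are at most $e^{CR}$, and their Gram determinant for the trace form has absolute value $|D|_v\ge e^{-CR}$. So an operator of norm $1$ has coordinates at most $e^{CR}$ in this basis. Conjugation by $h_v$ takes the basis to operators of norm at most $e^{CR}$, and therefore has norm at most $e^{CR}$. This norm is $\|\Ad h_v\|\,\|\Ad h_v^{-1}\|$. Thus $|h|\le CR$, and the set has measure at most $e^{CR}$.
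\end{proof}

\subsection{Fixed points in congruence actions}

\begin{prop}\label{prop:fix}
Let $(\gamma_i)$ be a frame that is $R$-short at some point, and choose lifts $\tilde\gamma_i\in\widetilde\Delta$. Let $\cP$ act continuously and transitively on a finite set $\Omega$. If the $\tilde\gamma_i$ have at least $e^{-R}|\Omega|$ common fixed points, then $|\Omega|\le e^{CR}$.
\end{prop}

For a fixed arithmetic group, fixed point estimates of this kind are proved in \cite{7s,FL}. What matters here is the uniformity in $k$ and $\bG$. The use of characters in Step 2 is modeled on \cite{Fr}.

\begin{proof}
By a fixed point we mean a common fixed point of the $\tilde\gamma_i$. Let $\cH<\cP$ be the stabilizer of a point of $\Omega$, and let $n_v\ge0$ be minimal with $P_v(n_v)\subset\cH$. As $\cH$ is open, almost all $n_v$ vanish, and $\prod_vP_v(n_v)\subset\cH$. Let $\fr$ be the product of the primes with $n_v>0$. For an ideal $\fa$, let $\Omega(\fa)$ be the set of $\cP(\fa)$-orbits in $\Omega$. These orbits have equal size, so the proportion of fixed points in $\Omega(\fa)$ is at least $e^{-R}$.

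\smallskip\noindent{\bf Step 1.}
Let $D$ be the discriminant of the frame. Each $\gamma_i$ preserves $\fL_v$, so $\tr(y\gamma_i)\in\cO_v$ for all $y\in\End\fL_v$. By Cramer's rule,
\begin{equation}\label{eq:end}
D\cdot\End\fL_v\subset\bigoplus_{i\le N^2}\cO_v\gamma_i\subset\End\fL_v .
\end{equation}
The module $[\fL_v,\fL_v]$ is invariant under the $\gamma_i$, hence under $D\cdot\End\fL_v$. Together with \eqref{eq:bracket}, this gives
\begin{equation}\label{eq:perfect}
[\fL_v,\fL_v]\supset 2D\fL_v\qquad\text{for every finite place }v.
\end{equation}

Suppose that $v\nmid D$. By \eqref{eq:end}, the elements $\gamma_1,\dots,\gamma_{N^2}$ reduce to a basis of $\End(\fL_v/\fp_v\fL_v)$. The Lie algebra of the unipotent radical of the special fiber of $\cG_v$ is a proper invariant subspace, so it is zero. Thus $\cG_v$ is reductive, and its special fiber is simply connected of the same type as $\tG$. Moreover, $\gamma_2$ is not a scalar modulo $\fp_v$, because $\gamma_1=1$. So it does not commute with all the $\gamma_i$ modulo $\fp_v$, and $\tilde\gamma_2$ is not central in $Q_v=P_v/P_v(1)$.

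\smallskip\noindent{\bf Step 2.}
We claim that $|\Omega(\fr)|\le e^{CR}$. Write $\fr=\fr_0\fr_1$, where $\fr_0$ collects the primes that divide $D$ or have norm less than $q_0$. Then $\Nm\fr_0\le C^d|\Nm D|\le e^{CR}$, and $|\Omega(\fr)|\le\Nm(\fr_0)^{2N}|\Omega(\fr_1)|$. So it suffices to bound $n=|\Omega(\fr_1)|$.

The group $\prod_{v\mid\fr_1}Q_v$ is transitive on $\Omega(\fr_1)$, so an irreducible character $\chi=\bigotimes\chi_v$ occurs at most $\chi(1)$ times in the permutation character. Let $\fa_\chi$ be the product of the primes at which $\chi_v$ is non-trivial. By \ref{ss:gluck} and Step 1,
\begin{equation*}
|\chi(\tilde\gamma_2)|\le\Nm(\fa_\chi)^{-1/4}\chi(1).
\end{equation*}
The permutation character is at least $e^{-R}n$ at $\tilde\gamma_2$. Put $T=(2e^R)^4$. The constituents with $\Nm\fa_\chi>T$ contribute at most $e^{-R}n/2$ to this value. There are at most $\zeta_k(2)T^2\le2^dT^2$ ideals of norm at most $T$, and therefore
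\begin{equation*}
\tfrac12e^{-R}n\le\sum_{\Nm\fa_\chi\le T}\chi(1)^2\le\sum_{\Nm\fa\le T}[\cP:\cP(\fa)]\le2^dT^{2N+2}.
\end{equation*}
The claim follows.

\smallskip\noindent{\bf Step 3.}
Next we show that, for every non-zero ideal $\fa$,
\begin{equation}\label{eq:double}
|\Omega(\fa^2)|\le e^{CR}\,|\Omega(\fa)|.
\end{equation}
The elements $\gamma_i-1$, $2\le i\le N^2$, span a hyperplane in $\End\fg$. The determinant is an irreducible polynomial of degree $N>1$, so it does not vanish identically on this hyperplane. Hence there are integers $0\le a_i\le N$ such that $y=\sum a_i(\gamma_i-1)$ is invertible. The estimate \eqref{eq:small} applies to $\det y$.

The fibers of $\Omega(\fa^2)\to\Omega(\fa)$ have equal size. Choose one in which the proportion of fixed points is at least $e^{-R}$, and take a fixed point as its base point. This identifies the fiber with a quotient $J$ of the abelian group $\cP(\fa)/\cP(\fa^2)$, on which the $\tilde\gamma_i$ act by conjugation. By \eqref{eq:layer}, $J$ is an equivariant quotient of $\prod_v\fa\fL_v$. The operator $y$ acts on $J$, since its coefficients are rational integers, and it kills the fixed points. Thus
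\begin{equation*}
e^{-R}|J|\le|\ker(y|_J)|=|J/yJ|\le\prod_v[\fL_v:y\fL_v]=|\Nm\det y|\le e^{CR},
\end{equation*}
which is \eqref{eq:double}.

\smallskip\noindent{\bf Step 4.}
We now bound the primes that occur to a high power:
\begin{equation}\label{eq:deep}
\sum_{n_v\ge8}n_v\log q_v\le CR .
\end{equation}
Put $b_v=\lceil n_v/3\rceil$ and $\fb=\prod\fp_v^{b_v}$, so that $\cP(\fb^3)\subset\cH$. Using \eqref{eq:layer} and a uniformizer at each place, identify both $\cP(\fb)/\cP(\fb^2)$ and $\cP(\fb^2)/\cP(\fb^3)$ with the finite Lie ring
\begin{equation*}
\fM=\prod_v\fM_v,\qquad\fM_v=\fL_v/\fp_v^{b_v}\fL_v .
\end{equation*}
Let $U,W\subset\fM$ be the respective images of $\cH\cap\cP(\fb)$ and $\cH\cap\cP(\fb^2)$. They are additive subgroups, though not necessarily $\cO$-modules. We have $[U,U]\subset W$, and $[\fM:U]=|\Omega(\fb^2)|/|\Omega(\fb)|\le e^{CR}$ by Step 3.

Let $\psi$ be an additive character of $\fM$ that is trivial on $W$. The radical $I$ of the alternating pairing $(x,x')\mapsto\psi([x,x'])$ is an $\cO$-submodule, since the bracket is $\cO$-bilinear. The image of $U$ in $\fM/I$ is isotropic, so its order is at most $|\fM/I|^{1/2}$. Hence $|\fM/I|\le[\fM:U]^2$, and the annihilator $\ft_\psi\subset\cO$ of $\fM/I$ has norm at most $e^{CR}$. The character $\psi$ is trivial on $\ft_\psi[\fM,\fM]$, so by \eqref{eq:perfect} it is trivial on $2D\ft_\psi\fM$. Note that $\Nm(2D\ft_\psi)\le e^{CR}$.

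Now let $n_v\ge8$. Then $n_v-2b_v\ge(n_v-4)/3\ge n_v/6$. Since $P_v(n_v-1)\not\subset\cH$ and $\cP(\fb^3)\subset\cH$, the subgroup $\fp_v^{n_v-1-2b_v}\fM_v$ is not contained in $W$. So at least half of the characters $\psi$ of $\fM/W$ are non-trivial on it, and for these $v(2D\ft_\psi)\ge n_v-2b_v$. Therefore the average of $\log\Nm(2D\ft_\psi)$ over all $\psi$ is at least $\frac1{12}\sum_{n_v\ge8}n_v\log q_v$. This proves \eqref{eq:deep}.

\smallskip\noindent{\bf Step 5.}
Step 2 and three applications of \eqref{eq:double} give $|\Omega(\fr^8)|\le e^{CR}$. An orbit of $\cP(\fr^8)$ in $\Omega$ has at most $\prod_{n_v>8}q_v^{N(n_v-8)}$ points, which is at most $e^{CR}$ by \eqref{eq:deep}.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:high} and \ref{thm:thin}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
We may assume that $G$ has trivial center. Since $\theta_r(\Gamma)\le\theta_r(\overline\Gamma)$, we may also assume that $\Gamma$ is a congruence lattice, and that $\theta=\theta_r(\Gamma)>0$. Let $R$ be given by Corollary \ref{cor:frames}, and let $Y\subset\Gamma\bs G$ be the set described there. The image of $Y$ in $\Lambda\bs G$ has volume at least $e^{-R}V(\Lambda)$. By Proposition \ref{prop:count}(2) and \eqref{eq:index},
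\begin{equation}\label{eq:top}
V(\Lambda)\le e^{CR},\qquad[\Lambda:\Delta]\le e^{CR}.
\end{equation}

The set $Y$ contains a proportion at least $e^{-R}$ of some fiber $\{\Gamma\lambda g:\lambda\in\Lambda\}$ of the covering $\Gamma\bs G\to\Lambda\bs G$. If $\Gamma\lambda g\in Y$, then $\lambda^{-1}\Gamma\lambda$ contains a frame that is $R$-short at $g$, and this frame fixes the point $\lambda^{-1}\Gamma$ of $\Lambda/\Gamma$. By Proposition \ref{prop:count}(1), a single such frame fixes a proportion at least $e^{-CR}$ of $\Lambda/\Gamma$. It therefore fixes such a proportion of some $\Delta$-orbit $\Omega\subset\Lambda/\Gamma$.

The $\Lambda$-conjugates of $\Gamma$ are congruence lattices, and $\widetilde\Delta$ is dense in $\cP$. So the action of $\widetilde\Delta$ on $\Omega$ extends continuously to $\cP$. Proposition \ref{prop:fix}, with $CR$ in place of $R$, gives $|\Omega|\le e^{CR}$. As $\Delta$ is normal in $\Lambda$, all its orbits have this size, and there are at most $[\Lambda:\Delta]$ of them. With \eqref{eq:top} we obtain
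\begin{equation*}
V(\Gamma)\le V(\Lambda)\,[\Lambda:\Delta]\,|\Omega|\le e^{CR}\le(2e^r/\theta)^{C'},
\end{equation*}
where $C'=C'(G)$. That is, $\theta\le2e^rV(\Gamma)^{-1/C'}$.
\end{proof}

We pass to finite subgroups by means of the following result of Samet.

\begin{prop}[{\cite[Proposition 3.1]{Sa}}]\label{prop:samet}
There are $\varepsilon_0>0$ and $m_0\ge1$, depending on $X$, with the following property. Let $\Gamma$ be a lattice of isometries of $X$, let $0<\eta<\varepsilon_0$, and suppose that no hyperbolic element of $\Gamma$ has minimal displacement at most $\eta$. Then every maximal finite subgroup $H<\Gamma$ fixes a point $x_H$ such that all elements of $\Gamma$ moving $x_H$ by less than $\eta/2m_0$ belong to $H$.
\end{prop}

For $s\ge0$ put $\Phi_s(\Gamma)=\sum|H|^s$, the sum being over the conjugacy classes of maximal finite subgroups of $\Gamma$. Thus $\Phi_0=f$.

\begin{lemma}\label{lem:phi}
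Let $G$ have trivial center, and let $\Gamma<G$ be an irreducible arithmetic lattice. Then
\begin{equation*}
\Phi_s(\Gamma)\le1+c(G,s)\,\theta_1(\Gamma)^{1/2}\,V(\Gamma).
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ has torsion, so that $\theta=\theta_1(\Gamma)>0$ and the maximal finite subgroups are non-trivial. The eigenvalues of a torsion element are roots of unity of degree at most $Nd$, hence of order at most $2(Nd)^2$. By Jordan's theorem, every finite subgroup has order at most $Cd^C$ (cf.\ \cite{GS}).

Let $\gamma\in\Gamma$ be hyperbolic, that is, semisimple of infinite order. Its characteristic polynomial on the $\Q$-vector space $\fg$ is integral, of degree $Nd$. By the theorems of Kronecker and Dobrowolski \cite{Do}, the logarithm of its Mahler measure is at least $1/(Cd)$. Only the places in $S$ contribute to this measure, so the minimal displacement of $\gamma$ is at least $1/(Cd)$. Thus Proposition \ref{prop:samet} applies with $1/(Cd)\le\eta\le1$. Put $\rho=\eta/2m_0$.

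The image in $\Gamma\bs X$ of the open ball of radius $\rho/4$ about $x_H$ is the quotient of this ball by $H$. It lies in the $1$-thin part, and its volume is at least $1/(Cd^C)$. If the images corresponding to $H$ and $H'$ meet, then a conjugate of $H'$ fixes a point at distance less than $\rho/2$ from $x_H$. This conjugate lies in $H$, and equals $H$ by maximality. Hence $f(\Gamma)\le Cd^C\theta V(\Gamma)$, and
\begin{equation*}
\Phi_s(\Gamma)\le(Cd^C)^{s+1}\,\theta\,V(\Gamma).
\end{equation*}
Finally, $d\le C\log(2/\theta)$ by Corollary \ref{cor:frames}, so $(Cd^C)^{s+1}\theta^{1/2}$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be the center of $G$, and $\Gamma'$ the image of $\Gamma$ in $G/Z$. The covolumes of $\Gamma$ and $\Gamma'$ are comparable. By Jordan's theorem for a maximal compact subgroup, there is $s=s(G)\ge1$ such that every finite subgroup of $G$ is generated by $s$ elements. Each finite subgroup of $\Gamma$ lies in the preimage of a maximal finite subgroup $H<\Gamma'$. This preimage has at most $(|Z||H|)^s$ subgroups, and at most as many elements. Hence
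\begin{equation}\label{eq:Fphi}
F(\Gamma)+t(\Gamma)\le2|Z|^s\,\Phi_s(\Gamma').
\end{equation}
If $\Gamma$ is irreducible, then Lemma \ref{lem:phi} and Theorem \ref{thm:thin} give
\begin{equation*}
\Phi_s(\Gamma')\le1+C\,V(\Gamma)V(\overline\Gamma)^{-\delta}
\end{equation*}
for some $\delta=\delta(G)\in(0,1)$. Since $V(\Gamma)\ge V(\overline\Gamma)\ge1/C$ by the Kazhdan--Margulis theorem, the term $1$ can be absorbed. This proves the assertions on irreducible lattices, and shows that $\Phi_s(\Gamma')\le CV(\Gamma')$ for them.

In general, $\Gamma'$ has finite index in a product $\prod\Gamma_i$ of irreducible arithmetic lattices in factors of $G/Z$. Let $\Gamma^+$ be the preimage of this product in $G$. We have $\Phi_s(\prod\Gamma_i)=\prod\Phi_s(\Gamma_i)$, so \eqref{eq:Fphi} yields $F(\Gamma^+)+t(\Gamma^+)\le CV(\Gamma^+)$. A conjugacy class under $\Gamma^+$ splits into at most $[\Gamma^+:\Gamma]$ classes under $\Gamma$, and the linear bound for $\Gamma$ follows.
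\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
The lattices in question are arithmetic, by Margulis' theorem.

In the cases listed in (1), the congruence subgroup problem has been solved: the congruence kernel of $\tG$ is central, and its order is at most the number of roots of unity in $k$ (see \cite[Chapter 9]{PlR} and \cite{PrR}). This number is $2$ if $k$ has a real place. Otherwise all archimedean places belong to $S$, so $d=2|S|$, and the number is again bounded in terms of $G$. Thus $[\overline\Gamma:\Gamma]\le C$ by \ref{ss:cong}, and (1) follows from Theorem \ref{thm:main}.

For (2), we have $V(\Gamma_n)\to\infty$ by the finiteness theorem of \cite{BP}. In view of \eqref{eq:Fphi} and Lemma \ref{lem:phi}, it suffices to show that $\theta_1(\Gamma_n)\to0$ when $G$ has trivial center. Suppose that $\theta_1(\Gamma_n)\ge\theta>0$ along a subsequence. By Theorem \ref{thm:thin}, the covolumes $V(\overline{\Gamma_n})$ are bounded. Using \cite{BP} again, we may conjugate and pass to a subsequence so that all $\Gamma_n$ lie in one lattice $\Lambda$.

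Choose a compact subset of $G$ whose image in $\Lambda\bs G$ has relative measure at least $1-\theta/2$. Only finitely many $\lambda\in\Lambda\setminus\{1\}$ satisfy $|g^{-1}\lambda g|\le1$ for some $g$ in this set, and their proportions of fixed points on $\Lambda/\Gamma_n$ add up to at least $\theta/2$. So, along a further subsequence, one element $\lambda\ne1$ fixes a proportion of $\Lambda/\Gamma_n$ that is bounded away from zero.

Let $\nu$ be a weak limit of the laws of the stabilizer of a uniformly random point of $\Lambda/\Gamma_n$. It is an invariant random subgroup of $\Lambda$, and it contains $\lambda$ with positive probability. A subgroup $\Lambda'<\Lambda$ of finite index is finitely generated, so containing $\Lambda'$ is an open and closed condition on subgroups. For large $n$, no conjugate of $\Gamma_n$ satisfies it. Hence $\nu$-almost every subgroup has infinite index. By \cite{AGV}, $\nu$ is the law of the stabilizers of a probability preserving action of $\Lambda$. But \cite[Theorem 1]{MY}, extending \cite{SZ}, states that in an ergodic probability preserving action of an irreducible higher rank lattice almost every stabilizer is central or of finite index. Applied to the ergodic components, this shows that $\nu$ is concentrated on the trivial subgroup, a contradiction.
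\end{proof}

\section{Constructions in \texorpdfstring{$\SU(n,1)$ and $\SO(2n,2)$}{SU(n,1) and SO(2n,2)}}\label{sec:ex}

\subsection{}
Say that $x\in X$ is \emph{isolated} for $\Gamma$ if it is the only fixed point of its stabilizer $\Gamma_x$. In that case $\Gamma_x$ is a maximal finite subgroup that determines $x$. So $f(\Gamma)$ is at least the number of orbits of isolated points. If $x$ is isolated and $\Gamma'\lhd\Gamma$ is a subgroup of finite index containing $\Gamma_x$, then $\Gamma x$ splits into $[\Gamma:\Gamma']$ orbits of points that are isolated for $\Gamma'$. Hence
\begin{equation}\label{eq:lower}
f(\Gamma')\ge[\Gamma:\Gamma'] .
\end{equation}
This is a variant of \cite[Proposition 4.1]{Sa}.

\begin{prop}
For every $n\ge2$ there are uniform arithmetic lattices $\Gamma_j<\SU(n,1)$ with $V(\Gamma_j)\to\infty$ and $\inf_jf(\Gamma_j)/V(\Gamma_j)>0$.
\end{prop}

\begin{proof}
It is enough to work in $G=\PU(n,1)$. By Kazhdan \cite{Ka}, there is a torsion-free uniform arithmetic lattice $\Gamma_0$, defined by a hermitian form over a CM field, whose first Betti number is positive. Let $\omega\ne0$ be a $\Gamma_0$-invariant harmonic $1$-form on $X$. The geodesic symmetry $\sigma_x$ at a point $x$ belongs to $G$. It commensurates $\Gamma_0$ when $x$ is a rational negative line, and such points are dense in $X$.

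If $\sigma_x^*\omega=-\omega$ for all rational $x$, then the same holds for all $x$. Then $\omega$ is invariant under the products $\sigma_x\sigma_{x'}$, which generate $G$. In particular $\sigma_x^*\omega=\omega$, which is absurd. So $\omega+\sigma_x^*\omega\ne0$ for some rational $x$. This harmonic form is invariant under the lattice
\begin{equation*}
\Gamma=\langle\sigma_x\rangle\cdot(\Gamma_0\cap\sigma_x\Gamma_0\sigma_x),
\end{equation*}
so there is an epimorphism $\Gamma\to\Z$. The point $x$ is isolated for $\Gamma$, and $\Gamma_x$ lies in the kernel. Let $\Gamma_j$ be the preimage of $j\Z$, and apply \eqref{eq:lower}.
\end{proof}

\subsection{}
For congruence lattices, no more than a power can be saved in general. Let $G=\SO(2n,2)^\circ$ with $n\ge2$, let $K=\SO(2n)\times\SO(2)$, and let $\Gamma=G\cap\GL_{2n+2}(\Z)$. The element $\sigma=\operatorname{diag}(-I_{2n},I_2)\in\Gamma$ acts as the geodesic symmetry at $o$. For a large prime $p$, let $\Gamma(p)$ be the kernel of reduction modulo $p$, and put $\Gamma_p=\langle\sigma\rangle\Gamma(p)$.

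By strong approximation, $\Gamma/\Gamma(p)$ has bounded index in the special orthogonal group over $\F_p$. Hence $V(\Gamma_p)$ is comparable to $p^{\dim G}$, and at least $p^{\dim K}/C$ cosets $\gamma\Gamma(p)$ commute with $\sigma$. For each of them $\gamma\sigma\gamma^{-1}\in\Gamma_p$, so $\gamma o$ is isolated for $\Gamma_p$. One $\Gamma_p$-orbit accounts for at most $2|\Gamma\cap K|$ cosets. Therefore
\begin{equation*}
f(\Gamma_p)\ge C^{-1}\,V(\Gamma_p)^{\dim K/\dim G}.
\end{equation*}
For this group, the exponent in Theorems \ref{thm:main} and \ref{thm:high} must satisfy $\delta\le\dim X/\dim G<2/n$.

\subsection{}\label{ss:ab}
Finally, suppose that $G$ has higher rank, and that $f\le cV^{1-\delta}$ holds for all irreducible lattices in $G$. Let $\Gamma$ be one with an isolated point $x$. Applying \eqref{eq:lower} to $\Gamma'=\Gamma_x[\Gamma,\Gamma]$, we obtain
\begin{equation*}
|H_1(\Gamma,\Z)|\le|\Gamma_x|\,[\Gamma:\Gamma']\le|\Gamma_x|\,c^{1/\delta}\,V(\Gamma)^{1/\delta-1}.
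\end{equation*}
Thus an extension of Theorem \ref{thm:high}(1) to the remaining uniform lattices would have to control their non-congruence abelian quotients.

\begin{thebibliography}{99}

\bibitem{7s} M.~Ab\'ert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. \textbf{185} (2017), 711--790.

\bibitem{AGV} M.~Ab\'ert, Y.~Glasner and B.~Vir\'ag, \emph{Kesten's theorem for invariant random subgroups}, Duke Math. J. \textbf{163} (2014), 465--488.

\bibitem{Be} M.~Belolipetsky, \emph{Counting maximal arithmetic subgroups}, Duke Math. J. \textbf{140} (2007), 1--33.

\bibitem{BL} M.~Belolipetsky and A.~Lubotzky, \emph{Manifolds counting and class field towers}, Adv. Math. \textbf{229} (2012), 3123--3146.

\bibitem{BP} A.~Borel and G.~Prasad, \emph{Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups}, Publ. Math. IH\'ES \textbf{69} (1989), 119--171.

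\bibitem{Br} E.~Breuillard, \emph{A height gap theorem for finite subsets of $\GL_d(\overline\Q)$ and nonamenable subgroups}, Ann. of Math. \textbf{174} (2011), 1057--1110.

\bibitem{Do} E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{FL} T.~Finis and E.~Lapid, \emph{An approximation principle for congruence subgroups}, J. Eur. Math. Soc. \textbf{20} (2018), 1075--1138.

\bibitem{Fr} M.~Fr\k{a}czyk, \emph{Strong limit multiplicity for arithmetic hyperbolic surfaces and $3$-manifolds}, Invent. Math. \textbf{224} (2021), 917--985.

\bibitem{FHR1} M.~Fr\k{a}czyk, S.~Hurtado and J.~Raimbault, \emph{Topological complexity of arithmetic locally symmetric spaces}, arXiv:2202.13619.

\bibitem{FHR2} M.~Fr\k{a}czyk, S.~Hurtado and J.~Raimbault, \emph{Benjamini--Schramm convergence of arithmetic locally symmetric spaces}, arXiv:2602.01784.

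\bibitem{GMSY} I.~Gekhtman, S.~Machado, O.~Solan and Y.~Yifrach, \emph{The structure of almost stationary measures}, arXiv:2608.01466.

\bibitem{GLM} T.~Gelander, A.~Levit and G.~Margulis, \emph{Effective discreteness radius of stabilizers for stationary actions}, Michigan Math. J. \textbf{72} (2022), 389--438.

\bibitem{GS} T.~Gelander and R.~Slutsky, \emph{A quantitative Selberg's lemma}, arXiv:2311.15976.

\bibitem{Gl} D.~Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra \textbf{174} (1995), 229--266.

\bibitem{Ka} D.~Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977), 235--248.

\bibitem{MY} S.~Machado and Y.~Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}, arXiv:2609.39424.

\bibitem{PlR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PrR} G.~Prasad and A.~Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre}, in: Collected papers of John Milnor V, Amer. Math. Soc., 2010.

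\bibitem{Sa} I.~Samet, \emph{On the number of finite subgroups of a lattice}, arXiv:1209.2484.

\bibitem{SZ} G.~Stuck and R.~J.~Zimmer, \emph{Stabilizers for ergodic actions of higher rank semisimple groups}, Ann. of Math. \textbf{139} (1994), 723--747.

\bibitem{Ti} J.~Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. \textbf{33}, part 1, Amer. Math. Soc., 1979, 29--69.

\end{thebibliography}

\end{document}
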